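\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\s}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\fy}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\lec}{\lesssim}
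\newcommand{\gec}{\gtrsim}
\newcommand{\ti}{\widetilde}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}

\begin{document}

\title[Sharpness of the scattering/blowup dichotomy]{Sharpness of the scattering/blowup dichotomy\\ for the critical Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing energy-critical Klein-Gordon equation in dimensions three, four and five, we find the exact range of energy $E$ and momentum $P$ in which every solution either scatters or blows up in finite time. It is $E\le\sqrt{m^2+|P|^2}$, where $m$ is the energy of the massless ground state. For every other $(E,P)$ we construct a forward global solution which does not scatter, although the equation has no nonzero static solution. In its rest frame, this solution concentrates the ground state in infinite time, supported by rotating radiation.
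\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with the focusing energy-critical nonlinear Klein-Gordon equation (NLKG)
\EQ{\label{NLKG}
 \ddot u-\De u+u=f(u):=|u|^{p-1}u,\qquad p:=\frac{d+2}{d-2},}
for real $u(t,x)$, $x\in\R^d$, $d\in\{3,4,5\}$. With $F(u):=|u|^{p+1}/(p+1)$, the conserved energy and momentum are
\[
 E(u):=\int\Big[\frac{\dot u^2+|\na u|^2+u^2}{2}-F(u)\Big]dx,\qquad P(u):=-\int\dot u\na u\,dx.
\]
By the Pohozaev identity, NLKG has no nonzero static solution. A ground state appears only after the mass is shifted to zero. With $\te:=(d-2)/2$, it is
\[
 W:=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\te},\qquad W_\la:=\la^{-\te}W(x/\la),\qquad -\De W_\la=f(W_\la),
\]
and its massless energy is $m:=\|\na W\|_2^2/d$.

For the massless wave equation, Kenig and Merle \cite{KM} proved that the solutions below the energy $m$ scatter or blow up. At the energy $m$ this fails because of $W$ itself, and the exceptions were classified by Duyckaerts and Merle \cite{DM}. Ibrahim, Masmoudi and Nakanishi proved the dichotomy for NLKG, first for $E<m$ \cite{IMN1} and then for $E=m$ \cite{IMN2}. Thus in the case of mass-shift the threshold energy carries no third type of solution.

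Above the threshold, the closest result is due to Roy \cite{Roy}. For $d=3,4,5$ and $E<m+\e$, he showed that a solution which leaves a small neighborhood of the ground states scatters or blows up, and that all four combinations in the two time directions occur. His theorem does not decide whether a solution can stay in that neighborhood for all future time. One might expect that it cannot, because the mass term pushes $W_\la$ toward $\la=0$ and nothing static is there to stop the collapse. In that case every forward global solution would scatter, up to some energy strictly greater than $m$.

We will prove that this is false at every energy $E>m$. So the theorem of \cite{IMN2}, once put in Lorentz invariant form, is optimal.

The mechanism is the following. Put $W_\la$, cut off at $|x|\sim1$, on top of a small background $v$, and let $h(t):=v(t,0)$. The scale $\la$ then feels a potential of the form
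\EQ{\label{well}
 \mu(\la)-h(t)\la^\te,\qquad \mu(\la):=\begin{cases}\la&(d=3)\\ \la^2\log(1/\la)&(d=4)\\ \la^2&(d=5),\end{cases}}
up to positive constants, where $\mu$ is the contribution of the mass. Since $\te<2$, this has a negative minimum at some $\la>0$ whenever $h>0$.

The first difficulty is to keep $h$ positive. A free Klein-Gordon wave has no time frequency in $(-1,1)$, so its value at a point oscillates. We use instead a free wave which vanishes at $x=0$ and rotates almost rigidly. The spherical mean of its nonlinearity is almost static, and generates a positive decreasing $h$.

The second difficulty is to keep the solution in the shrinking well \eqref{well}. We do this without a refined ansatz or an asymptotic equation for $\la$. Because $h$ is decreasing, the energy relative to the background decreases backward in time. A one-sided virial estimate shows that it decreases fast enough, and this confines $\la$ from both sides.

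Several ingredients come from earlier work on the wave equation, for which concentrating solutions were constructed in \cite{KST} in finite time and in \cite{DK} in infinite time. That the value of the radiation at the origin drives the scale is the basis of Jendrej's construction \cite{J}. We follow his scheme of backward approximation, shooting and weak limit, which goes back to \cite{Me,CMM}. Virial functionals with slowly varying cut-offs were used for modulation parameters in \cite{RS,J,JL}. Chen, Holmer and Shen \cite{CHS} recently used nonradial radiation to steer a soliton of the five-dimensional wave equation, by quadratic impulses rather than by a static field. We are not aware of an earlier construction of concentration in infinite time for \eqref{NLKG}.

\subsection{Main result}
Let $\cH:=H^1\times L^2$ and $\vec u:=(u,\dot u)$. A solution on an interval $I$ means one with $\vec u\in C(I;\cH)$ and $u\in L^p_{loc}(I;L^{2p})$. It scatters as $t\to\I$ if $\vec u-\vec U\to0$ in $\cH$ for some solution $U$ of the free Klein-Gordon equation, and likewise as $t\to-\I$.

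\begin{theorem}\label{main}
Let $d\in\{3,4,5\}$ and $(E,P)\in\R\times\R^d$.
\begin{enumerate}
\item If $E\le\sqrt{m^2+|P|^2}$, then every solution of \eqref{NLKG} with energy $E$ and momentum $P$ either is global and scatters in both time directions, or blows up in finite time in both directions.
\item If $E>\sqrt{m^2+|P|^2}$, then there is a solution on $[0,\I)$ with energy $E$ and momentum $P$ which does not scatter as $t\to\I$.
\end{enumerate}
\end{theorem}

Part (1) is deduced from \cite{IMN1,IMN2} by the Lorentz transform, a device used already in \cite{KM,IMN2}. The main point is part (2), which comes from the following.

\begin{theorem}\label{conc}
Let $d\in\{3,4,5\}$, $E>m$ and $p<\s<8p/7$. There are a solution $u$ of \eqref{NLKG} on some $[T_0,\I)$, even in $x$ and with energy $E$, a free solution $U$, and a function
\EQ{\label{rate}
 \la(t)\sim\la_0(t):=\begin{cases}t^{-2\s}&(d=3,5)\\ t^{-\s}/\log t&(d=4),\end{cases}}
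such that as $t\to\I$,
\EQ{\label{asym}
 \|\na(u-U-W_{\la(t)})\|_2+\|u-U\|_2+\|\dot u-\dot U\|_2\to0.}
\end{theorem}

Our solutions are not radial, and we do not decide whether radial ones exist. Nor do we treat $d\ge6$, where \eqref{well} has no well, or the exponential nonlinearity in $d=2$.

\subsection{Notation and some preliminary estimates}
We write $\LR{\cdot|\cdot}$ for the $L^2$ pairing, $\LR{x}:=\sqrt{1+|x|^2}$, $B_r:=\{|x|<r\}$, and $\Box_1:=\p_t^2-\De+1$. The Strichartz estimate (see \cite{IMN1,Roy})
\EQ{\label{Str}
 \|\vec y\|_{L^\I_t\cH}+\|y\|_{L^p_tL^{2p}_x}\lec\|\vec y(t_0)\|_\cH+\|\Box_1y\|_{L^1_tL^2_x}}
gives the standard local theory: wellposedness, finite propagation speed and small data scattering. A solution scatters as $t\to\I$ if and only if its $L^p_tL^{2p}_x$ norm is finite near $t=\I$. Moreover, there is $\e_0>0$ with the following property.
\begin{enumerate}
\item[(LT)] For each compact set in $\cH$, the solutions with data within distance $\e_0$ of that set have a common existence time and a common bound in $L^p_tL^{2p}_x$.
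\end{enumerate}
We use the results of \cite{IMN1,IMN2} in the following form.
\begin{enumerate}
\item[(D)] A solution with $E(u)\le m$ either is global and scatters in both time directions, or blows up in finite time in both directions.
\end{enumerate}

Let $\La:=x\cdot\na+\te$, $L_\la:=-\De-f'(W_\la)$ and $\phi^\la:=\la^{-d/2}\phi(x/\la)$. We recall the spectral properties of $L_1$ (see \cite{DM,J}). It has exactly one negative eigenvalue $-k^2$. The eigenfunction $\rho$ is radial, smooth and exponentially decaying, with $\|\rho\|_2=1$ and $\LR{\rho|\La W}=0$. The kernel in $\dot H^1$ is spanned by $\La W$ and the $\p_jW$. Fix a radial $Z\in C_0^\I$ with $\LR{Z|\La W}\ne0$. Then for even $g\in\dot H^1$ with $\LR{g|Z^\la}=0$,
\EQ{\label{coer}
 \LR{L_\la g|g}\ge c\|\na g\|_2^2-C\la^{-2}\LR{g|\rho^\la}^2.}

\section{Reduction by the Lorentz transform}
In this section we derive Theorem \ref{main} from (D) and Theorem \ref{conc}.

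\begin{lemma}\label{boost}
Let $\cL$ be a Lorentz boost and $u$ a solution on $[0,\I)$. After extending $u$ to an exterior cone, $u\circ\cL$ is a solution on some $[T,\I)$, and its energy-momentum is $\cL^{-1}(E(u),P(u))$. It scatters as $t\to\I$ if and only if $u$ does. If it extends to a global solution scattering in both directions, then so does $u$.
\end{lemma}
\begin{proof}
The boost of a free solution is a free solution of comparable energy. The Duhamel integral is a superposition of free solutions, each vanishing on a hyperplane $t=s$ and truncated to one side of it. Such a truncation commutes with $\na_{t,x}$. Hence by Minkowski, \eqref{Str} holds with $y\circ\cL$ in place of $y$ on the left side. By density, $y\circ\cL$ is continuous in the energy space.

For large $r$, $\vec u(0)$ agrees on $|x|>r$ with the data of a small global solution. By finite propagation speed, we may extend $u$ by that solution to $\Gamma:=\{|x|>r+|t|\}$. For large $T$ and any $T'>T$, the set $\cL(\{T\le t\le T'\})$ lies in $\Gamma':=\Gamma\cup\{0\le t\le T''\}$ for some $T''$. On $\Gamma'$, $u$ solves the linear equation with data $\vec u(0)$ and source $1_{\Gamma'}f(u)\in L^1_tL^2_x$. So $u\circ\cL$ is a solution on $[T,\I)$.

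The region between $\{t=0\}$ and $\cL(\{t=T\})$ also lies in $\Gamma'$. In it, the quadratic part of the energy-momentum tensor has divergence $f(u)\na_{t,x}u=\na_{t,x}F(u)$, and both this and $F(u)$ are integrable. The divergence theorem, justified by density, gives the transformation of $(E,P)$.

If $u$ scatters as $t\to\I$, we may take $T''=\I$. Then $u\circ\cL\in L^p_tL^{2p}_x$ on $[T,\I)$, so it scatters. In the same way, the boost of a global solution scattering in both directions is again such a solution.

The converse statements follow by applying $\cL^{-1}$ to $u\circ\cL$. The resulting solution agrees with $u$ on $\cL(\{t\ge T\})$. This set contains the section of any forward light cone at a sufficiently late time, so the two solutions coincide by finite propagation speed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $E\le\sqrt{m^2+|P|^2}$. Then some boost makes the energy at most $m$. Indeed, the infimum of $(E-\ell\cdot P)/\sqrt{1-|\ell|^2}$ over $|\ell|<1$ is attained and equals $\sqrt{E^2-|P|^2}$ if $E>|P|$, and it is nonpositive otherwise. If $u$ is global in one direction, say forward, then the boosted solution is global and scatters in both directions by (D). So does $u$, by Lemma \ref{boost}. This proves (1).

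For (2), apply Theorem \ref{conc} with the energy $\sqrt{E^2-|P|^2}>m$. The solution is even, so its momentum is zero. It does not scatter, since $\|u(t)\|_{p+1}\to\|W\|_{p+1}$ by \eqref{asym}, whereas this norm tends to $0$ for free solutions. A boost and a time translation give the required solution.
\end{proof}

\section{Rotating radiation}
From now on $\ga:=\s/p\in(1,8/7)$. The aim of this section is to construct the background.

\begin{proposition}\label{bg}
Let $E_0>0$. There are a free solution $U$ with $\|\vec U\|_\cH^2=2E_0$, and functions $u^*$ and $v$ defined for large $t$, all even in $x$ and continuous in the energy space, such that $\|\vec u^*-\vec U\|_\cH\to0$ as $t\to\I$ and, with $h(t):=v(t,0)$,
\EQ{\label{v bd}
 \|v\|_{W^{1,\I}}+\|\dot v\|_{W^{1,\I}}\lec t^{-\ga},\qquad h\sim t^{-\s},\qquad -\dot h\sim t^{-\s-1}.}
Moreover:
\begin{enumerate}
\item If $d=3,4$, then $u^*=v$ and $\|\Box_1v-f(v)\|_2\lec t^{1-2\ga-\s}$.
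\item If $d=5$, then $u^*$ solves \eqref{NLKG}, and $\zeta:=u^*-v$ satisfies
\EQ{\label{zeta}
 \|\zeta\|_{C^{1/2}_x}\lec t^{-11/6},\qquad \int^\I t^\s|\zeta(t,0)|\,dt<\I.}
\end{enumerate}
\end{proposition}

We use the following notation. $\cR_s$ is the rotation by the angle $s$ in the $(x_1,x_2)$ plane, and $q_n(x):=\re(x_1+ix_2)^n$. The kernel of $(1-\De)^{-1}$ is $G$, and $\overline{\phi}$ is the spherical mean of $\phi$. Let
\[
 n_1:=2,\qquad n_2:=\begin{cases}8&(d=3)\\4&(d=4,5),\end{cases}\qquad
 \cI\fy(t):=\int_t^\I\frac{\sin((s-t)\LR{\na})}{\LR{\na}}\fy(s)\,ds.
\]

\subsection{A nonzero static field}
For $\Om>1/2$ and real $\be_j\in C^\I(\Sp^{d-1})$, put
\[
 \ka_j:=\sqrt{n_j^2\Om^2-1},\qquad \Phi_j(x):=\int_{\Sp^{d-1}}\cos(\ka_jx\cdot\om)\,q_{n_j}(\om)\be_j(\om)\,d\om.
\]

\begin{lemma}\label{nonzero}
There are $\Om>1/2$ and even, $\cR_s$-invariant $\be_1,\be_2$ with disjoint supports such that $h_*:=\int Gf(\Phi_1+\Phi_2)\,dx>0$.
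\end{lemma}
\begin{proof}
Fix an even, $\cR_s$-invariant $\be_1\ge0$, not identically zero, whose support is not the whole sphere. Since $\int q_2\be_1\,d\om=0$, Taylor expansion gives $|\ka_1^{-2}\Phi_1|\lec|x|^2$, and $\ka_1^{-2}\Phi_1\to-cq_2$ with $c>0$ as $\Om\searrow1/2$. Write $n:=n_2$ and
\[
 J_\Om(\om):=\int_{\R^d}\cos(\ka_2x\cdot\om)\,G\,|\ka_1^{-2}\Phi_1|^{p-1}dx.
\]
This is an even real analytic function on the sphere, because $G$ decays exponentially.

We claim that $\int J_\Om q_n\,d\om>0$ for $\Om$ close to $1/2$. Its limit as $\Om\searrow1/2$ is a positive multiple of
\EQ{\label{lim int}
 \int_{\R^d}G\,|q_2|^{p-1}\Big[\int_{\Sp^{d-1}}\cos(\ka x\cdot\om)q_n(\om)\,d\om\Big]dx,\qquad\ka:=\sqrt{n^2/4-1}.}
By Funk--Hecke, the bracket is a radial function times $q_n$. So we may replace $|q_2|^{p-1}$ by its projection onto $q_n$ on each sphere, which is $c'|x|^{2(p-1)-n}q_n$. The constant $c'$ has the sign of $\int_0^{2\pi}|\cos2s|^{p-1}\cos(ns)\,ds$. This is positive: for $d=3$ expand $\cos^4 2s$, and for $n=4$ note that $\cos4s$ has mean zero and is an increasing function of $|\cos2s|$.

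Now $2(p-1)-n\le0$, so $G|x|^{2(p-1)-n}$ is a positive superposition of Gaussians $e^{-\tau|x|^2}$. By Hecke's identity, and since $4$ divides $n$, the Fourier transform of $q_ne^{-\tau|x|^2}$ is $q_n(\xi)$ times a positive radial function. Hence \eqref{lim int} is a positive multiple of $\int q_n^2\,d\om$, which proves the claim.

Fix such an $\Om$. The average of $J_\Om q_n$ over the rotations $\cR_s$ is analytic and not identically zero. So it does not vanish identically outside $\supp\be_1$, and we can choose an even, invariant $\be_2$ supported there with $\int J_\Om q_n\be_2\,d\om\ne0$. This means that $\int Gf'(\Phi_1)\Phi_2\,dx\ne0$. On the other hand $\int Gf(\Phi_1)\,dx=0$, since $\cR_{\pi/2}$ changes the sign of $\Phi_1$. It remains to multiply $\be_2$ by a small constant of the right sign.
\end{proof}

\subsection{The free wave}
With $\om=\xi/|\xi|$ and real $\chi_j\in C_0^\I(0,\I)$, let
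\[
 \psi_j(t,x):=\int_{\R^d}e^{i(x\cdot\xi-t\LR{\xi})}(\om_1+i\om_2)^{n_j}\be_j(\om)\chi_j(|\xi|)\,d\xi.
\]
These are free solutions, even in $x$, and $\psi_j(t,\cR_sx)=e^{in_js}\psi_j(t,x)$. By Fourier inversion in time, we can choose $\chi_j(\ka_j)$ so that $\re\int_\R e^{in_j\Om s}\psi_j(s,x)\,ds=\Phi_j(x)$. Define
\[
 U:=U_1+U_2,\qquad U_j(t,x):=\re\int_\R\LR{s}^{-\ga}e^{-in_j\Om s}\psi_j(t-s,x)\,ds.
\]
Since $\ga>1$, $U$ is a free solution with data in every Sobolev space. It is nonzero, as follows from \eqref{h asym} below. Multiplying $\be_1$ and $\be_2$ by a common positive constant, we may assume $\|\vec U\|_\cH^2=2E_0$. Note that $U(t,0)=0$.

By stationary phase, all derivatives of $\psi_j$ are $O((1+|t|+|x|)^{-d/2})$. Splitting the integral for $U_j$ at $|s-t|=t/2$, we obtain for $t\ge1$ and all $\al$
\[
 |\p_{t,x}^\al U|\lec b(t,x):=t^{-\ga}\LR{x}^{-\te}1_{|x|\le t}+(t+|x|)^{-d/2}.
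\]
Since $\te(p-1)=2$, $p\te=d/2+1$ and $p<\s<p+1$, we have
\EQ{\label{b bd}
 b\lec t^{-\ga},\quad \LR{x}^2b^{p-1}\lec t^{1-p},\quad \|b^p\|_2\lec t^{-\s},\quad \|\LR{x}b^p\|_2\lec t^{-p}.}

In the rotating frame, the wave varies slowly:
\[
 \ti U_j(t,x):=U_j(t,\cR_{\Om t}x)=\re\int_\R\LR{t-s}^{-\ga}e^{in_j\Om s}\psi_j(s,x)\,ds.
\]
Using $\LR{t-s}^{-1}\lec t^{-1}\LR{s}$, we get for $l=0,1,2$
\[
 |\p_t^l\ti U_j|\lec t^{-\ga-l}M_j(x),\qquad M_j(x):=\int_\R\LR{s}^4|\psi_j(s,x)|\,ds.
\]
By nonstationary phase, $\psi_j(s,x)$ decays rapidly in $|s|+|x|$ if $|s|\gg|x|$, and also if $x/|x|$ stays away from $\supp\be_j$. Hence $M_j\lec\LR{x}^5$. As the two supports are disjoint, $\min(M_1,M_2)$ is rapidly decreasing.

Let $S:=\overline{f(U)}$. Since $\cR_{\pi/n_j}$ changes the sign of $\ti U_j$, we have $\overline{f(\ti U_j)}=0$. Thus $S$ is the spherical mean of
\[
 \Xi:=f(\ti U_1+\ti U_2)-f(\ti U_1)-f(\ti U_2).
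\]
In all three dimensions, $|f''(y_1+y_2)-f''(y_1)|\lec|y_2|^{1/3}(|y_1|+|y_2|)^{p-7/3}$. So the chain rule gives
\[
 |\p_t^l\Xi|\lec t^{-\s-l}\min(M_1,M_2)^{1/3}\max(M_1,M_2)^{p-1/3}\qquad(l=0,1,2),
\]
which is rapidly decreasing in $x$. As $G,\na G\in L^1$, the function $z_0:=G*S$ satisfies
\EQ{\label{z0}
 \|\p_t^lz_0\|_{W^{1,\I}\cap H^2}\lec t^{-\s-l}\quad(l=0,1,2),\qquad \Box_1z_0=S+\ddot z_0.}

Finally, $t^\ga\ti U_j\to\Phi_j$ and $t^{\ga+1}\p_t\ti U_j\to-\ga\Phi_j$ pointwise, with polynomial bounds in $x$. Since $z_0(t,0)=\int Gf(\ti U_1+\ti U_2)\,dx$, dominated convergence gives
\EQ{\label{h asym}
 t^\s z_0(t,0)\to h_*>0,\qquad t^{\s+1}\dot z_0(t,0)\to-\s h_*.}

\subsection{The background in three and four dimensions}
Here $f$ is a polynomial, so $\|f(U)\|_{H^4}\lec t^{-\s}$ by \eqref{b bd}. The same bound holds for its spherical mean $S$. Let
\[
 z_1:=\cI[f(U)-S],\qquad u^*=v:=U+z_0+z_1.
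\]
Then $\|\vec z_1\|_{H^5\times H^4}\lec t^{1-\s}\le t^{-\ga}$. The spherical means of $z_1$ vanish, so $z_1(t,0)=0$ and $h=z_0(t,0)$. Hence \eqref{v bd} follows from \eqref{b bd}--\eqref{h asym} and the Sobolev embedding. Moreover $\Box_1v-f(v)=\ddot z_0+f(U)-f(v)$. Its $L^2$ norm is at most a constant times
\[
 t^{-\s-2}+t^{-\ga(p-1)}t^{1-\s}\lec t^{1-2\ga-\s},
\]
because $p\ge3$. This proves Proposition \ref{bg} for $d=3,4$.

\subsection{The background in five dimensions}
Now $p=7/3$ and $7/3<\s<8/3$. The well is too shallow to tolerate the error of the previous subsection, so we use an exact solution. On the time interval $(T,\I)$, define
\begin{align*}
 \|y\|_{X_T}&:=\|\vec y\|_{L^\I_t\cH}+\|\LR{x}^{-1}(y,\na_{t,x}y)\|_{L^2_{t,x}},\\
 \|\fy\|_{Y_T}&:=\inf_{\fy=\fy_1+\fy_2}\big(\|\LR{x}\fy_1\|_{L^2_{t,x}}+\|\fy_2\|_{L^1_tL^2_x}\big).
\end{align*}

\begin{lemma}\label{Kato}
We have $\|\cI\fy\|_{X_T}\lec\|\fy\|_{Y_T}$. If $\cI\fy$ is continuous, then also
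\[
 \|(\cI\fy)(t,0)\|_{L^2(T,\I)}\lec\|\fy\|_{Y_T}+\|\na\fy\|_{Y_T}.
\]
\end{lemma}
\begin{proof}
The first bound is the Kato smoothing estimate (cf.~\cite{DA}). We recall how it follows from the uniform resolvent estimate \cite{Ag,KY}
\[
 \|\LR{x}^{-1}\na^j(-\De-z)^{-1}\LR{x}^{-1}\|_{L^2\to L^2}\lec\LR{z}^{(j-1)/2}\qquad(j=0,1,\ z\notin[0,\I)).
\]
By Plancherel in time, the weighted part of $\|\cI\fy_1\|_{X_T}$ is bounded by $\|\LR{x}\fy_1\|_{L^2_{t,x}}$. The energy identity then bounds the other part. By duality, the weighted norm of a free solution is bounded by its energy, and this handles $\fy_2$ by Minkowski.

For the second bound we may mollify $\fy$ in $x$. Polar coordinates and Plancherel in time give, for $d=5$,
\[
 \int_\R|(e^{it\LR{\na}}\phi)(0)|^2dt\lec\int|\xi|^3\LR{\xi}|\hat\phi|^2d\xi\lec\|\phi\|_{H^2}^2.
\]
Let $y$ be $\cI\fy$ multiplied by a smooth cut-off which equals $1$ on $[s,s+1]\times B_1$ and vanishes if $t\ge s+2$ or $|x|\ge2$. By Duhamel,
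\[
 \|y(t,0)\|_{L^2(s,s+1)}\lec\|\Box_1y\|_{L^1(s,s+2;H^1)}.
\]
The right side is bounded by the $L^1(s,s+2;H^1(B_2))$ norms of $\fy$, $\cI\fy$ and $\na_{t,x}\cI\fy$. Sum the squares over $s=T,T+1,\dots$, and apply the first bound to $\fy$ and $\na\fy$.
\end{proof}

We solve $z=\cI f(U+z)$ in the set of even functions satisfying
\EQ{\label{z set}
 \sum_{|\al|\le2}\|\p_x^\al z\|_{X_T}\le KT^{-11/6}\qquad\text{for all }T\ge T_1.}
Write $|z|_l:=\sum_{|\al|\le l}|\p_x^\al z|$. For $|\al|\le2$, the chain rule and Young's inequality give
\[
 |\p_x^\al f(U+z)|\lec b^p+b^{p-1}|z|_2+\big(|z|^{p-1}|z|_2+|z|_1^p\big).
\]
We put the first two terms into the weighted part of $Y_T$, using \eqref{b bd}. The last term has $L^2$ norm $\lec\|z\|_{H^3}^p$, since $H^3\subset L^\I$ and $H^2\subset L^{2p}$. So the $Y_T$ norms of the three terms are bounded respectively by constants times
\EQ{\label{three}
 T^{-11/6},\qquad KT^{-19/6},\qquad K^pT^{-59/18}.}
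By Lemma \ref{Kato}, the set \eqref{z set} is preserved if $K$ and then $T_1$ are large. The map is a contraction there for the norm $L^\I_t\cH$, since $\|b\|_\I^{p-1}+\|z\|_\I^{p-1}\lec t^{-\ga(p-1)}$ is integrable. The set is complete for this norm. Thus we obtain a solution $u^*:=U+z$ of \eqref{NLKG}.

Let $v:=U+z_0$, which satisfies \eqref{v bd} by \eqref{b bd}--\eqref{h asym}. Then $\zeta=z-z_0$. The first bound in \eqref{zeta} follows from \eqref{z0}, \eqref{z set} and $H^3\subset C^{1/2}$. For the second, we have
\[
 \zeta=\cI[f(U)-S]+\cI\fy,\qquad \fy:=f(U+z)-f(U)-\ddot z_0.
\]
The first term is in $C_tH^3$ with zero spherical means, so it vanishes at $x=0$. Next,
\[
 |\fy|_1\lec b^{p-1}|z|_1+|z|^{p-1}|z|_1+|\ddot z_0|_1.
\]
By \eqref{z0} and the last two bounds in \eqref{three}, $\|\fy\|_{Y_T}+\|\na\fy\|_{Y_T}\lec T^{-19/6}$. Lemma \ref{Kato} and Cauchy--Schwarz now give
\[
 \int_T^{2T}t^\s|\zeta(t,0)|\,dt\lec T^{\s+1/2-19/6}=T^{\s-8/3},
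\]
which is summable over dyadic $T$. This completes the proof of Proposition \ref{bg}.

\section{Concentration in infinite time}
We now prove Theorem \ref{conc}. Take $U$, $u^*$ and $v$ from Proposition \ref{bg} with $E_0=E-m$. We look for an even solution of the form $u=u^*+w$. The equation for $w$ is
\EQ{\label{eq w}
 \Box_1w=f(v+w)-f(v)+R,}
where
\[
 R:=\begin{cases}f(v)-\Box_1v&(d=3,4)\\ f(u^*+w)-f(u^*)-f(v+w)+f(v)&(d=5).\end{cases}
\]

\subsection{Energy near the ground states}
If $w(t)$ is close in $\dot H^1$ to some $W_\la$, the implicit function theorem gives a $C^1$ function $\la(t)$ such that
\[
 w=W_\la+g,\qquad\LR{g|Z^\la}=0.
\]
Put
\[
 \eta^2:=\|\na g\|_2^2+\|w\|_2^2+\|\dot w\|_2^2,\qquad a:=\la^{-1}\LR{g|\rho^\la}.
\]
We work in the region $\la,\eta\le\e_1$, for a small fixed $\e_1$, and for large $t$. Differentiating the orthogonality condition gives $|\dot\la|\lec\eta$.

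With $\mu=\mu(\la)$ as in \eqref{well}, direct computation yields
\begin{gather*}
 \|W_\la\|_{L^2(B_2)}^2+\|\La W_\la\|_{L^2(B_2)}^2+\la^{2\te}+\la^{\te+1}\lec\mu,\\
 \|W_\la\|_{L^2(B_r)}^2\gec r\mu\qquad(\sqrt\la\le r\le1).
\end{gather*}
By Hardy's inequality, $\|g\|_{L^2(B_r)}\lec r\eta$. Hence
\EQ{\label{mass}
 \|w\|_2\ge c\sqrt{r\mu}-Cr\eta\quad(\sqrt\la\le r\le1),\qquad\mu\lec\eta^2.}
Fix a radial $\chi\in C_0^\I(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Then
\EQ{\label{tg}
 w=\chi W_\la+\ti g,\qquad\|\ti g\|_{H^1}\lec\eta.}

The interaction between $v$ and $w$ is measured by
\[
 N(v,w):=F(v+w)-F(v)-F(w)-f(v)w.
\]
Let $c_0:=\int W^pdx$.

\begin{lemma}\label{inter}
Suppose that $|\phi_0|\le K$ and $|\phi(x)-\phi_0|\le K\min(1,|x|)$. Then
\begin{align*}
 \int\phi\,\p_vN(v,w)\,dx&=c_0\phi_0\la^\te+O(K\eta^2),\\
 \int\phi\,N(v,w)\,dx&=c_0\phi_0h\la^\te+O(Kt^{-\ga}\eta^2).
\end{align*}
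\end{lemma}
\begin{proof}
We have $\p_vN=f(v+w)-f(v)-f'(v)w$ and $|v|\le1$. Separating the cases $|w|\le|v|$ and $|w|>|v|$, we get
\[
 |\p_vN-f(w)|\lec w^2+|w|^q,\qquad q:=\max(2,p-1).
\]
The integral of the right side is $O(\eta^2)$. For $d=3$ this uses \eqref{tg} and $\|W_\la\|_4^4\sim\mu$. Next, $W^{p-1}\in L^{2d/(d+2)}$ because $d\le5$, and so
\[
 \|f(w)-f(\chi W_\la)\|_1\lec\|W_\la^{p-1}\|_{\frac{2d}{d+2}}\|\ti g\|_{p+1}+\|\ti g\|_p^p\lec\la^\te\eta+\eta^p\lec\eta^2.
\]
Finally $\int W_\la^p\,dx=c_0\la^\te$ and $\int|x|W_\la^p\,dx\lec\la^{\te+1}\lec\eta^2$. This proves the first formula, using only $|v|\le1$. The second follows from it, since $N(v,w)=\int_0^1v\,(\p_vN)(sv,w)\,ds$.
\end{proof}

Define the relative energy by
\[
 \cE(t):=E(w)-m-\int N(v,w)\,dx.
\]
We have $E(w)-m=\frac12(\|\dot w\|_2^2+\|w\|_2^2+\LR{L_\la g|g})+O(\eta^3)$. So \eqref{coer} and Lemma \ref{inter} give
\EQ{\label{E bd}
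 c\eta^2-Ca^2\le\cE+c_0h\la^\te\le C\eta^2.}
The energy identity for \eqref{eq w}, together with Lemma \ref{inter} for $\phi=\dot v$, gives
\EQ{\label{E dot}
 \dot\cE=-\int\dot v\,\p_vN\,dx+\LR{R|\dot w}=-c_0\dot h\la^\te+O(t^{-\ga}\eta^2+\|R\|_2\eta).}

\subsection{The bootstrap region}
With $\la_0$ as in \eqref{rate}, let
\[
 A(t):=t^{-\s}\la(t)^\te,\qquad D(t):=t^{-\s}\la_0(t)^\te,\qquad\nu(t):=\sqrt{D(t)/t}.
\]
Then $A\sim h\la^\te$, and $D\sim\mu(\la_0)$ is the depth of the well. The function $\mu(\la)\la^{-\te-1/2}$ is nondecreasing for small $\la$. Therefore
\EQ{\label{mu/A}
 \mu\lec(\la/\la_0)^{1/2}A\quad(\la\le\la_0),\qquad \mu\gec(\la/\la_0)^{1/2}A\quad(\la\ge\la_0).}
The unstable and stable modes are $a_\pm:=\LR{\dot w|\rho^\la}\pm ka$.

We will choose a small $\de>0$ and then a large $T_0$ depending on $\de$. The constants below do not depend on $\de$, $T_0$ or the final time $T$, unless indicated. We consider solutions on subintervals of $[T_0,\I)$ on which
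\EQ{\label{boot}
 \la,\eta\le\e_1,\qquad\cE\le-\de D,\qquad|a_-|\le\nu,\qquad|a_+|\le2\nu.}
Since $a^2\lec D/t\ll\de D$, \eqref{E bd} implies $\eta^2+\de D\lec A$. Then $\mu\lec A$ by \eqref{mass}, and so $\la\lec\la_0$ by \eqref{mu/A}. In summary, \eqref{boot} implies
\EQ{\label{apri}
 \eta^2+\de D\lec A\lec D,\qquad \de^{1/\te}\la_0\lec\la\lec\la_0.}

It also implies that
\EQ{\label{R bd}
 \|R\|_2\lec e(t)\sqrt D,\qquad e(t)\lec t,\qquad\int^\I e(t)\,dt<\I,}
for a function $e$ depending only on the background. For $d=3,4$, take $e:=t^{1-2\ga}\sqrt{\log t}$. For $d=5$ we have $|R|\lec|\zeta|(|w|+|w|^{4/3})$, together with
\[
 \|W_\la^{4/3}\|_2\sim\la^{1/2},\qquad\||x|^{1/2}W_\la^{4/3}\|_2\sim\la\lec\eta.
\]
So \eqref{zeta} and \eqref{tg} give $\|R\|_2\lec\la^{1/2}|\zeta(t,0)|+t^{-11/6}\eta$. Since $\la_0^{1/2}=t^\s\sqrt D$, we may take $e:=t^\s|\zeta(t,0)|+t^{-11/6}$.

As $\ga>1$, it follows from \eqref{v bd}, \eqref{E dot} and \eqref{R bd} that
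\EQ{\label{mono}
 \dot\cE\ge cA/t-Ce(t)D.}

\subsection{The virial estimate}
The lower bound $A\gec\de D$ is too weak to close the bootstrap with \eqref{mono}. The next lemma improves it on average, from $\de$ to $1/\log(1/\de)$.

\begin{lemma}\label{avg}
There is $C_1>0$ such that, if \eqref{boot} holds on $J=[s,s+\tau]$ with $\tau:=C_1\log(1/\de)$, then $\int_JA\,dt\gec D(s)$.
\end{lemma}
\begin{proof}
Since $\tau\le T_0\le s$, we have $D\sim D(s)$ on $J$. For $0<\e<1$, take a radial $\psi\in C_0^\I(B_\e)$ with $0\le\psi\le1$, $\psi=1$ on some ball $B_{r_\e}$, and $|x||\na\psi|\le\e$. Let
\[
 V:=-\LR{\dot w|\psi\La w}+\int_s^t\LR{R|\psi\La w}\,dt'.
\]
We have $\|\psi\La w\|_2\lec\sqrt\mu+\eta\lec\eta$. By \eqref{R bd}, the integral is at most $\de D(t)$ in absolute value if $T_0$ is large. Hence $|V|\lec A$ by \eqref{apri}.

Write \eqref{eq w} as $\ddot w=\De w+f(w)-w+\p_wN+R$. Integration by parts gives
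\begin{align*}
 \dot V={}&\int\Big(\psi+\frac{x\cdot\na\psi}{2}\Big)(\dot w^2-w^2)\,dx\\
 &+\int\Big[(\na\psi\cdot\na w)\La w-(x\cdot\na\psi)\Big(\frac{|\na w|^2}{2}-F(w)\Big)\Big]dx\\
 &+\int\big[\psi\,(\La v)\,\p_vN+(x\cdot\na\psi)N\big]dx.
\end{align*}
For the last line we used Euler's identity $w\p_wN+v\p_vN=(p+1)N$ and $\te(p+1)=d$. The formula holds for energy solutions by density in the linear equation.

Since $\|w\|_{L^2(B_\e)}^2\lec\mu+\e^2\eta^2$, the first line is at least $-C(\mu+\e\eta^2)$. The second line is bounded in absolute value by
\[
 C\e\int_{|x|>r_\e}\Big[|\na w|^2+\frac{w^2}{|x|^2}+|w|^{p+1}\Big]dx\le C\e\eta^2+C_\e\la^{2\te}.
\]
By Lemma \ref{inter}, the third line equals $\te c_0h\la^\te+O_\e(t^{-\ga}\eta^2)$. Altogether, using $\eta^2\lec A$,
\[
 \dot V\ge(c-C\e-C_\e t^{-\ga})A-C_\e\mu.
\]
Fix a small $\e$. By \eqref{mu/A}, we can then fix a small $c_1>0$, independent of $\de$, such that $\dot V\gec A$ whenever $\la\le c_1\la_0$.

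Suppose that $\la\le c_1\la_0$ on all of $J$. Then $\dot V\gec|V|+\de D(s)$ on $J$, so $\sinh^{-1}(V/(\de D(s)))$ has derivative $\gec1$. As $|V|\lec D(s)$, this forces $\tau\lec\log(1/\de)$, which is false for large $C_1$.

Hence $\la(s_1)>c_1\la_0(s_1)$ for some $s_1\in J$, and $\mu\gec D$ at that time. Applying \eqref{mass} with a small fixed $r$, and $\eta\lec\sqrt D$, we get $\|w(s_1)\|_2\gec\sqrt D$. Since $\|\dot w\|_2\lec\sqrt D$, this lower bound persists on a subinterval of $J$ of length $\gec1$. On that subinterval, $A\gec\eta^2\ge\|w\|_2^2\gec D$.
\end{proof}

\subsection{Solutions on finite intervals}
\begin{lemma}\label{finite}
There are $\de>0$ and $T_0$ such that, for every $T>T_0$, some even solution $u=u^*+w$ exists and satisfies \eqref{boot} on $[T_0,T]$.
\end{lemma}
\begin{proof}
For $y\in[-1,1]$, solve \eqref{NLKG} backward from the data
\[
 w(T)=\chi W_\la,\qquad\dot w(T)=(y\nu(T)+ka(T))\rho^\la,\qquad\la=c_2\la_0(T).
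\]
Here $g(T)=(\chi-1)W_\la$ is orthogonal to $Z^\la$, and $a(T)$ is exponentially small in $1/\la$. Thus at $t=T$,
\[
 a_-=y\nu,\qquad|a_+|<2\nu,\qquad\eta^2\lec\mu+D/T.
\]
By \eqref{E bd} and \eqref{mu/A}, we can fix $c_2>0$ so small that $\cE(T)\le-cD(T)$ for all large $T$. So \eqref{boot} holds at $t=T$ for small $\de$.

Let $I_y\subset[T_0,T]$ be the maximal interval containing $T$ on which the solution exists and satisfies \eqref{boot}. By \eqref{tg} and \eqref{apri}, $\vec u$ stays on $I_y$ within distance $\e_0$ of the compact set
\EQ{\label{cpt}
 \{\vec u^*(t)+(\chi W_\la,0)\mid T_0\le t\le T,\ c_\de\la_0(t)\le\la\le C\la_0(t)\}.}
So by (LT), the solution exists in a neighborhood of $I_y$, and $I_y=[t_y,T]$ is closed. The first condition in \eqref{boot} holds strictly on $I_y$, by \eqref{apri}.

Next we improve the second condition. For $t\in I_y$, \eqref{mono} gives
\[
 \cE(t)\le-cD(T)-c\int_t^T\frac{A(s)}{s}\,ds+CD(t)\int_{T_0}^\I e(s)\,ds.
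\]
If $T\le2t$, then $D(T)\sim D(t)$. If $T>2t$, we apply Lemma \ref{avg} on $\sim t/\tau$ disjoint subintervals of $[t,2t]$, and find that the first integral is $\gec D(t)/\log(1/\de)$. In both cases
\[
 \cE(t)\le-\Big[\frac{c}{\log(1/\de)}-C\int_{T_0}^\I e(s)\,ds\Big]D(t)\le-2\de D(t),
\]
provided that $\de$ is fixed small enough and then $T_0$ is large enough.

It remains to control $a_\pm$. Since $\LR{\rho|\La W}=0$ and $|\dot\la|\lec\eta$, we have $\la\dot a=\LR{\dot w|\rho^\la}+O(\eta^2)$. Next,
\[
 \De w+f(w)=-L_\la g+O(W_\la^{p-2}g^2+|g|^p),\qquad|\p_wN|\lec|v||w|^{p-1}+|w|.
\]
Using $\la\|\rho^\la\|_{p+1}\sim1$ and $\la\|\rho^\la\|_{d/(d-2)}\sim\la^\te$, we obtain
\[
 \la\p_t\LR{\dot w|\rho^\la}=k^2a+O(\eta^2+\la\eta+t^{-\ga}\la^\te+\la\|R\|_2).
\]
Now $\la^\te\lec\eta\lec\sqrt D\le t^{-1}$ and $\la\lec t^{-2}$. So by \eqref{R bd} all the errors are $O(\sqrt D/t)$, and
\[
 \la\dot a_\pm=\pm ka_\pm+O(t^{-1/2}\nu).
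\]
Since $|\dot\nu|\lec\nu/t$, it follows that
\EQ{\label{trans}
 \pm\p_t(a_\pm/\nu)^2>0\qquad\text{whenever }|a_\pm|\ge\nu\text{ on }I_y.}
In particular $|a_+|<2\nu$ on $I_y$.

Suppose that $t_y>T_0$ for all $y$. By what we have shown, $|a_-(t_y)|=\nu(t_y)$. By \eqref{trans}, $t_y$ is the first time, going backward, at which this equality holds, and the crossing is transversal. So $y\mapsto a_-(t_y)/\nu(t_y)$ is a continuous map from $[-1,1]$ to $\{\pm1\}$. It takes the values $\pm1$ at $y=\pm1$, which is impossible. Hence $t_y=T_0$ for some $y$.
\end{proof}

\subsection{The limit solution}
Let $u_n$ be the solution given by Lemma \ref{finite} for $T=n$, with scale $\la_n$. On each compact time interval, $\vec u_n$ stays within distance $\e_0$ of a fixed compact set of the form \eqref{cpt}. By (LT), $u_n$ is bounded there in the energy space and in $L^p_tL^{2p}_x$. Moreover $\ddot u_n$ is bounded in $H^{-1}$, and the $\la_n$ are uniformly Lipschitz.

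Passing to a subsequence, we have $\vec u_n(t)\rightharpoonup\vec u(t)$ in $\cH$ and $\la_n(t)\to\la(t)$ for every $t\ge T_0$, while $u_n\to u$ in $L^2_{loc}$ and almost everywhere. The limit $u$ is even, belongs to $L^p_{loc}L^{2p}_x$, and solves \eqref{NLKG} in the sense of distributions. Since $f(u)\in L^1_{loc}L^2_x$, it is continuous in $\cH$, and hence a solution on $[T_0,\I)$.

By \eqref{apri} and weak lower semicontinuity, $\la\sim\la_0$ and
\[
 \|\na(u-u^*-W_\la)\|_2+\|u-u^*\|_2+\|\dot u-\dot u^*\|_2\lec\sqrt{D(t)}.
\]
Together with $\|\vec u^*-\vec U\|_\cH\to0$, this proves \eqref{asym}.

Finally, $\|U(t)\|_{p+1}\to0$, and so $\LR{\na U|\na W_\la}=\LR{U|W_\la^p}\to0$. Letting $t\to\I$ in the conserved energy, we obtain
\[
 E(u)=m+\tfrac12\|\vec U\|_\cH^2=E.
\]
This completes the proof of Theorem \ref{conc}. \qed

\end{document}
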